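\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\bd}{\mathsf{bd}}
\newcommand{\inter}{\mathsf{int}}
\newcommand{\torso}{\mathsf{torso}}
\newcommand{\prot}{\mathsf{prot}}
\newcommand{\twmod}{\mathsf{tw}\text{-}\mathsf{mod}_{\eta}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\cmso}{\mathrm{CMSO}_2}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zc}{\mathcal{Z}}

\title{Dynamic Meta-Kernelization on All Graphs\\ in Worst-Case Logarithmic Time}
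\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bertram, Haun, Jensen, and Korhonen showed how to maintain an approximately optimal protrusion decomposition of a topological-minor-free graph in $\OO(\log n)$ amortized time per update, and derived dynamic linear kernels for many problems. We remove both the amortization and the restriction on the graph.

For every $c$, we give a deterministic data structure that maintains an $(\OO_c(p),\OO(c))$-protrusion decomposition of an arbitrary graph, where $p$ is the least number for which the graph has a $(p,c)$-protrusion decomposition. An update takes $\OO_c(\log n)$ time in the worst case and changes $\OO_c(1)$ protrusions. Consequently, all dynamic kernels of Bertram et al., such as the one for dominating set on planar graphs, can be maintained in optimal-order worst-case time $\OO(\log n)$. We also obtain dynamic linear kernels for structural parameters on classes of bounded expansion and on general graphs.

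The main tool is a new balancing scheme, which also solves the dynamic treewidth problem without amortization. For a graph of treewidth at most $k$, it maintains a tree decomposition of width at most $9k+8$, together with any dynamic programming on it, in $2^{\OO(k)}\log n$ worst-case time per update. Korhonen [FOCS 2025] had obtained this bound in the amortized sense.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A kernelization algorithm replaces an instance of a hard problem by an equivalent instance whose size is bounded in terms of a parameter. A dynamic kernelization algorithm keeps such an instance up to date while the input changes. Bertram, Haun, Jensen, and Korhonen~\cite{BHJK25} recently made the classical linear kernels on sparse graphs dynamic, with logarithmic amortized update time.

We achieve the same bound in the worst case, and extend the underlying data structure to all graphs. We begin with an example. Throughout, an \emph{update} inserts or deletes an edge or an isolated vertex, and $|G|=|V(G)|+|E(G)|$.

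\begin{theorem}\label{thm:domset}
For a dynamic planar graph $G$, one can deterministically maintain a planar graph $K$ that has the same domination number $\opt(G)$ and satisfies $|K|=\OO(\opt(G))$. Each update to $G$ takes $\OO(\log|G|)$ worst-case time and causes $\OO(1)$ updates to $K$.
\end{theorem}

\paragraph{Protrusions and linear kernels.}
A \emph{$(p,c)$-protrusion decomposition} is a rooted tree decomposition in which the root has at most $p$ children, the root bag has at most $p$ vertices, and every other bag has at most $c$ vertices. The subtrees at the children of the root are its \emph{protrusions}. Let $\prot_c(G)$ be the least $p$ for which $G$ has such a decomposition.

Generalizing the planar dominating set kernel of Alber, Fellows, and Niedermeier~\cite{AFN04}, Bodlaender et al.~\cite{BFL16} showed that, for problems with \emph{finite integer index} (FII), every protrusion can be replaced by a gadget of constant size. Their meta-theorem and its successors~\cite{FLST20,KLP16,GHO17} obtain linear kernels by bounding $\prot_c(G)$. Let $\twmod(G)$ be the least number of vertices whose deletion leaves treewidth at most $\eta$. For every graph $H$ and every $\eta$, there is a computable $c$ such that all $H$-topological-minor-free graphs $G$ satisfy
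\begin{equation}\label{eq:sparse}
\prot_c(G)=\OO_{H,\eta}(\twmod(G)+1);
\end{equation}
see~\cite{KLP16,KST18} and~\cite[Section~4.1]{BHJK25}. Subscripts of $\OO$ indicate a computable dependence of the hidden factor.

The main theorem of Bertram et al.~\cite[Theorem~1.2]{BHJK25} maintains a protrusion decomposition that matches~\eqref{eq:sparse}, in $\OO_{H,\eta}(\log|G|)$ amortized time, under the promise that $G$ remains $H$-topological-minor-free. Their conclusions name two possible improvements of that theorem. One is a worst-case time bound, which they expect to require first removing the amortization from Korhonen's dynamic treewidth data structure~\cite{Kor25}. The other is to approximate the best protrusion decomposition of a general graph, where \eqref{eq:sparse} fails.

\paragraph{Our contribution.}
We obtain both improvements at once. An \emph{automaton} is a bottom-up dynamic program on a tree decomposition; see Section~\ref{sec:parse}.

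\begin{theorem}\label{thm:main}
There is a deterministic data structure that, given an integer $c\ge1$ and an arbitrary dynamic graph $G$, maintains an $(\OO_c(\prot_c(G)),\,162c)$-protrusion decomposition of $G$. Initialization takes $\OO_c(|G|\log|G|)$ time, and each update takes $\OO_c(\log|G|)$ time in the worst case. An update adds or removes $\OO_c(1)$ vertices of the root bag and $\OO_c(1)$ protrusions, and leaves all other protrusions untouched.

The run of any automaton with evaluation time $\tau$ can be maintained on the protrusions, at the cost of a factor $\tau$ in the running times.
\end{theorem}

By~\eqref{eq:sparse}, this contains the main theorem of~\cite{BHJK25}. Some loss in the second parameter is necessary. An $n$-vertex path has $\prot_2=1$, but closing it into a cycle forces all $n$ vertices into the root bag if the other bags must have size at most $2$.

\paragraph{Dynamic treewidth.}
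Bodlaender~\cite{Bod93} maintained tree decompositions of fully dynamic graphs of treewidth $2$ in worst-case logarithmic time, and asked about larger treewidth. Korhonen, Majewski, Nadara, Pilipczuk, and Soko{\l}owski~\cite{KMN23} achieved amortized time $n^{o(1)}$ for every fixed treewidth bound $k$. Korhonen~\cite{Kor25} improved this to amortized time $2^{\OO(k)}\log n$, with width $9\,\tw(G)+8$. We match his bounds in the worst case.

\begin{theorem}\label{thm:tw}
Let $G$ be an initially empty dynamic graph whose treewidth never exceeds a given $k\ge1$. There is a deterministic data structure with worst-case update time $2^{\OO(k)}\log|G|$ that maintains a rooted binary tree decomposition of $G$ of width at most $9\,\tw(G)+8$ and depth $2^{\OO(k)}\log|G|$. The run of any automaton with evaluation time $\tau$ can be maintained at the cost of a factor $\tau$.
\end{theorem}

The representation differs from that of~\cite{Kor25,BHJK25} in one respect. In both theorems, the bounded-width trees consist of immutable nodes, each storing its bag, its automaton state, and pointers to its children. An update creates logarithmically many nodes and may reuse subtrees built earlier. It is not a prefix-rebuilding update in the sense of~\cite{KMN23}; we return to this in Section~\ref{sec:concl}.

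\paragraph{Dynamic meta-kernelization.}
Protrusion replacement turns Theorem~\ref{thm:main} into a kernelization theorem with no promise on the input. The definitions are recalled in Section~\ref{sec:problems}.

\begin{theorem}\label{thm:kernel}
Fix a parameterized graph problem $\Pi$ with FII, a $\cmso$-definable class $\Gc$ (possibly all graphs), and $c\ge1$. For an arbitrary dynamic graph $G$, one can deterministically maintain a graph $K$ and an integer $\Delta\ge0$ such that
\begin{enumerate}
\item for every $j$, we have $(G,j)\in\Pi$ if and only if $(K,j-\Delta)\in\Pi$;
\item $K\in\Gc$ if and only if $G\in\Gc$; and
\item $K$ has $\OO(\prot_c(G))$ vertices, and all but $\OO(\prot_c(G))$ of its edges are edges of $G$.
\end{enumerate}
Initialization takes $\OO(|G|\log|G|)$ time. Each update takes $\OO(\log|G|)$ worst-case time and causes $\OO(1)$ updates to $K$.
\end{theorem}

\begin{corollary}\label{cor:kernel}
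For a suitable constant $c$, the graph $K$ of Theorem~\ref{thm:kernel} satisfies $|K|=\OO(m+1)$ in each of the following cases.
\begin{enumerate}
\item[(a)] $G\in\Gc$, the class $\Gc$ excludes a topological minor, $\Pi$ is linearly treewidth-bounding on $\Gc$, and $m=\opt_\Pi(G)$.
\item[(b)] $G$ lies in a fixed class of bounded expansion, and $m$ is the least number of vertices whose deletion leaves treedepth at most a fixed $d$.
\item[(c)] $G$ is arbitrary, and $m$ is the least number of edges whose deletion leaves treewidth at most a fixed $\eta$.
\end{enumerate}
\end{corollary}

Case (a) is the worst-case version of~\cite[Theorem~1.3]{BHJK25}, and covers every problem listed there. Case (b) makes the kernels of Gajarsk\'y et al.~\cite{GHO17} dynamic for problems with FII. As observed in~\cite{BHJK25}, the lower bound of P\u{a}tra\c{s}cu and Demaine~\cite{PD06} rules out update time $o(\log|G|)$ in case (a), for example for \textsc{Feedback Vertex Set}, even with amortization. So the update time of Theorem~\ref{thm:kernel} is optimal. Like its predecessors, that theorem is not constructive in $\Pi$.

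\paragraph{Our techniques.}
From Korhonen~\cite{Kor24,Kor25} we take hierarchies of well-linked edge sets, their basic properties, and the idea of isolating the ends of an edge before updating it. From Bertram et al.~\cite{BHJK25} we take the plan of following each update by a bounded number of merges at the root, found by a local search that groups connected candidates by their boundary.

There are two new ingredients. The first is a balancing scheme whose only balance invariant is a global bound on the number of nodes on each level. The second is to require of \emph{every} set in the hierarchy that each of its components sees its whole boundary. Bertram et al.\ use this property only for the candidates of their local search. As an invariant, it replaces both their sparsity argument and their uncrossing argument.

\paragraph{Related work.}
Clustering level by level, with unary nodes allowed, goes back to Frederickson's topology trees~\cite{Fre85}. Our repair step resembles the redistribution of grandchildren in Brown's B-slack trees~\cite{Bro14}, and a global balance criterion appears in Andersson's general balanced trees~\cite{And99}; the bounds for those two structures are amortized. Recent work uses amortized dynamic treewidth for detour queries~\cite{DPR26}, studies dynamic domination in sparse graphs~\cite{BNPZ26,BS26}, and extends static protrusion machinery~\cite{SW26}. We know of no earlier worst-case logarithmic bound for general fixed treewidth, and of no earlier dynamic protrusion decomposition for general graphs.

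\paragraph{Organization of the paper.}
Section~\ref{sec:overview} sketches the proofs, and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:existence} shows that a large root always admits a small merge, and Section~\ref{sec:search} shows how to find one. Section~\ref{sec:balance} presents the balancing scheme; it is independent of the previous two sections. We prove Theorems~\ref{thm:main} and~\ref{thm:tw} in Section~\ref{sec:assemble}, and the kernelization results in Section~\ref{sec:kernel}.

\section{Overview}\label{sec:overview}

We partition the vertices and edges of $G$ into \emph{clusters}, which are well-linked sets of bounded treewidth. The boundaries of the clusters form the root bag. Each cluster is represented by a tree of bounded degree whose nodes are again clusters.

\paragraph{Balancing.}
The leaves of these trees are on level $0$, and the children of a node are one level below it. Let $n_i$ count the non-root nodes on level $i$, over all trees. We maintain $n_i\le |G|/2^i$, which bounds the height. An update splits the nodes on $\OO(1)$ leaf-to-root paths, and so adds $\OO(1)$ nodes to each level.

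If a node has several children whose average degree is below $5$, we can redistribute its grandchildren among fewer children. This lowers one count $n_i$ and changes no other. If no such repair is possible for level $i$, then $n_i\le n_{i+1}+n_{i-1}/5$, and this inequality is false for the level that maximizes $2^in_i$. Hence some overfull level can always be repaired, and $\OO(\log|G|)$ repairs restore the invariant. A repair may take place far from the update. However, the repaired node represents the same subgraph as before, so nothing above it has to be recomputed.

\paragraph{Controlling the root.}
Compare our clusters with an optimal protrusion decomposition. Few clusters have a vertex of the optimal root bag in their interior. In any other cluster, each component lies in a single optimal protrusion. Since each component sees the whole boundary of the cluster, that boundary also lies in a single optimal protrusion, and we assign the cluster to it. The clusters assigned to one protrusion have a union of small treewidth. If there are many of them, a bounded number can be merged.

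We need the optimum to drop by only $\OO(1)$ per update, so that $\OO(1)$ merges keep up with it. The path and the cycle show that $\prot_c$ does not have this property. We therefore compare with the smaller parameter
\begin{equation}\label{eq:protstar}
\prot^*_c(G)=\min_{D\subseteq E(G)}\bigl(|D|+\prot_c(G-D)\bigr)\le\prot_c(G).
\end{equation}

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and the graph with no vertices has treewidth $0$. We use the word RAM model, with vertices named by integers. In running times, $\log x$ means $\max(1,\log_2x)$.

\subsection{Hypergraphs and clusters}

A hypergraph consists of a finite set $E$ of \emph{items}, each item $e$ having a vertex set $V(e)$. The \emph{support hypergraph} $\Hc(G)$ of a graph $G$ has an item $e_v$ with $V(e_v)=\{v\}$ for each vertex $v$, and an item $e_{uv}$ with $V(e_{uv})=\{u,v\}$ for each edge $uv$. It has $|G|$ items.

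For $A\subseteq E$, put
\[
V(A)=\bigcup_{e\in A}V(e),\qquad \bd(A)=V(A)\cap V(E\setminus A),\qquad \inter(A)=V(A)\setminus\bd(A),
\]
and $\lambda(A)=|\bd(A)|$. The boundaries of $A\cup A'$ and $A\setminus A'$ are contained in $\bd(A)\cup\bd(A')$. The function $\lambda$ is symmetric and submodular~\cite{RS91}, so
\begin{equation}\label{eq:submod}
\lambda(A\cup A')+\lambda(A\cap A')\le\lambda(A)+\lambda(A'),\qquad
\lambda(A\setminus A')+\lambda(A'\setminus A)\le\lambda(A)+\lambda(A').
\end{equation}
Let $G[A]$ be the graph on $V(A)$ obtained by making each $V(e)$, $e\in A$, a clique, and let $\tw(A)=\tw(G[A])$. This quantity is monotone in $A$.

The \emph{components} of $A$ are the classes of the equivalence relation on $A$ generated by sharing a vertex of $\inter(A)$. If $Y$ is a union of components of $A$, then $\bd(Y)=V(Y)\cap\bd(A)$, and the components of $Y$ are components of $A$.

The set $A$ is \emph{well-linked} if it has no partition $(A_1,A_2)$ with $\lambda(A_1),\lambda(A_2)<\lambda(A)$. It is \emph{uniform} if every component of $A$ has boundary $\bd(A)$. A \emph{weak cluster} is a nonempty well-linked set, and a \emph{strong cluster} is a uniform weak cluster. A single item is a strong cluster. Statements about ``clusters'' hold for either kind, used consistently. Theorem~\ref{thm:main} uses strong clusters and Theorem~\ref{thm:tw} uses weak ones.

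The next lemma is standard; see~\cite{RS95,Kor25}.

\begin{lemma}\label{lem:wltw}
If $A$ is well-linked, then $\lambda(A)\le3(\tw(A)+1)$.
\end{lemma}
\begin{proof}
By~\cite[Lemma~7.20]{CFK15}, there is a partition $(L,S,L')$ of $V(A)$ such that $|S|\le\tw(A)+1$, no edge of $G[A]$ joins $L$ to $L'$, and each of $L,L'$ contains at most $\frac23\lambda(A)$ vertices of $\bd(A)$. Let $A_1$ be the items of $A$ that meet $L$, and let $A_2=A\setminus A_1$. Then $\bd(A_1)\subseteq S\cup(L\cap\bd(A))$ and $\bd(A_2)\subseteq S\cup(L'\cap\bd(A))$. Well-linkedness gives $\lambda(A)\le|S|+\frac23\lambda(A)$.
\end{proof}

A \emph{family} is a collection $\Ac$ of pairwise disjoint clusters. We write $\bd(\Ac)$, $\lambda(\Ac)$, and $\tw(\Ac)$ for the values on $\bigcup\Ac$. The hypergraph $\torso(\Ac)$ has one item with vertex set $\bd(Z)$ for each $Z\in\Ac$, which we identify with $Z$, and one further item with vertex set $\bd(\Ac)$. The boundary of a subfamily $\Sc\subseteq\Ac$ in the torso equals $\bd(\bigcup\Sc)$. We call the components of $\Sc$ in the torso the \emph{blocks} of $\Sc$. They are generated by the relation that the boundaries of two members share a vertex outside $\bd(\Sc)$, so they do not depend on $\Ac$.

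For weak clusters, the following is Korhonen's transitivity lemma~\cite{Kor24,Kor25}.

\begin{lemma}\label{lem:lift}
A subfamily $\Sc\subseteq\Ac$ is a cluster of $\torso(\Ac)$ if and only if $A=\bigcup\Sc$ is a cluster.
\end{lemma}
\begin{proof}
If $A$ is well-linked, then so is $\Sc$. Suppose that $A$ is not well-linked. Among the partitions $(A_1,A_2)$ with $\lambda(A_1),\lambda(A_2)<\lambda(A)$, take one that splits the fewest members of $\Sc$. Suppose it splits $Z$. Since $Z$ is well-linked, we may assume $\lambda(Z\cap A_1)\ge\lambda(Z)$. As $Z\setminus A_2=Z\cap A_1$, the inequalities~\eqref{eq:submod} give $\lambda(A_1\cup Z)\le\lambda(A_1)$ and $\lambda(A_2\setminus Z)\le\lambda(A_2)$. This contradicts our choice. So no member is split, and $\Sc$ is not well-linked.

Now let the members be uniform, and let $\Cc$ be a block of $\Sc$. The set $\bigcup\Cc$ is a union of components of $A$. If $\Cc=\{Z\}$, these are the components of $Z$, and they have boundary $\bd(Z)$. If $|\Cc|\ge2$, each $Z\in\Cc$ has a boundary vertex in $\inter(A)$, and every component of $Z$ contains that vertex. Thus $Z$ lies within one component of $A$, and so $\bigcup\Cc$ is a single component. In both cases, every component of $A$ inside $\bigcup\Cc$ has boundary $\bd(\Cc)$. Hence $A$ is uniform exactly when $\Sc$ is.
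\end{proof}

\begin{lemma}[{\cite[Lemma~7.1]{Kor24}}]\label{lem:test}
Given a hypergraph and a set $A$ of items, one can either certify that $A$ is well-linked or find a partition $(A_1,A_2)$ with $\lambda(A_1),\lambda(A_2)<\lambda(A)$. The time is $2^{\OO(\lambda(A))}$ times a polynomial in the size of the hypergraph.
\end{lemma}

Put $\kappa(\ell)=2^\ell$ for weak clusters and $\kappa(\ell)=2^{\ell(\ell+3)/2}$ for strong clusters. The weak case of the next lemma is from~\cite{Kor25}.

\begin{lemma}\label{lem:partition}
A family $\Ac$ with $\lambda(\Ac)\le\ell$ can be partitioned into at most $\kappa(\ell)$ subfamilies whose unions are clusters. The time is polynomial in $\kappa(\ell)$ and the size of $\torso(\Ac)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:lift} we may work in the torso. We use induction on $\ell$. A nonempty set with empty boundary is a strong cluster. In the weak case, if $\Ac$ is not well-linked, we split it by Lemma~\ref{lem:test} and recurse on both parts with $\ell-1$. In the strong case, we first group the blocks by their boundary, obtaining at most $2^\ell$ uniform subfamilies with $\lambda\le\ell$. We split each one that is not well-linked and recurse on its two parts. This gives at most $2^{\ell+1}\kappa(\ell-1)=\kappa(\ell)$ subfamilies.
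\end{proof}

\subsection{Parse trees and automata}\label{sec:parse}

A \emph{parse tree} of a nonempty item set $A$ is a rooted tree whose leaves are the items of $A$ and whose internal nodes have two children each. We identify a node with the set $Y$ of leaves below it, and the node stores $\bd(Y)$. The \emph{bag} of a leaf $e$ is $V(e)$, and the bag of a node with children $Y_1,Y_2$ is $\bd(Y_1)\cup\bd(Y_2)$. The \emph{width} is the largest bag size minus one. A parse tree of a family $\Ac$ is a parse tree of $\Ac$ in $\torso(\Ac)$.

\begin{lemma}\label{lem:parse}
The bags form a tree decomposition of $G[A]$ whose root bag contains $\bd(A)$. If every node has $\lambda\le\ell$, then the bags of internal nodes have size at most $3\ell/2$.
\end{lemma}
\begin{proof}
The leaves cover all vertices and edges. For a vertex $v$, let $Y_v$ be the lowest node containing all items of the hypergraph incident with $v$, or the root if there is none. The bags containing $v$ are those on the paths from the leaves incident with $v$ up to $Y_v$, so they form a subtree. The bag of any node $Y$ contains $\bd(Y)$. If $Y$ has children $Y_1,Y_2$, each vertex of its bag lies in at least two of $\bd(Y),\bd(Y_1),\bd(Y_2)$.
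\end{proof}

An \emph{automaton} assigns a state to each node of a parse tree in $\Hc(G)$. The state of a leaf is computed from its item and boundary. The state of an internal node is computed from its boundary and the boundaries and states of its children. Each computation takes time at most $\tau\ge1$, the \emph{evaluation time}, for the widths under consideration. The automata of~\cite{KMN23,Kor25,BHJK25} instead read an edge at the highest bag containing both its ends. To simulate them, let the state of $Y$ also carry the edges of $Y$ with both ends in $\bd(Y)$.

\begin{lemma}\label{lem:refine}
Let $\Ac$ be a nonempty family with $\tw(\Ac)\le j$ and $\lambda(\Ac)\le6(j+1)$. Given $\torso(\Ac)$, but not $j$, one can compute in time $2^{\OO(j+1)}|\Ac|^{\OO(1)}$ a parse tree of $\Ac$ in which every node has $\lambda\le6(j+1)$. Its width is at most $9j+8$.
\end{lemma}
\begin{proof}
We split subfamilies $\Sc$ with $|\Sc|\ge2$ from the top down. If $\Sc$ is not well-linked, Lemma~\ref{lem:test} splits it into two parts of smaller boundary. Otherwise we split off an arbitrary member $Z$. In that case Lemmas~\ref{lem:wltw} and~\ref{lem:lift} bound both $\lambda(\Sc)$ and $\lambda(Z)$ by $3(j+1)$, so $\lambda(\Sc\setminus\{Z\})\le6(j+1)$. The leaf bags have size at most $3(j+1)$, and Lemma~\ref{lem:parse} bounds the other bags.
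\end{proof}

\begin{lemma}\label{lem:cut}
Suppose that $\Ac$ has a parse tree in which every node has $\lambda\le\ell$, and let $m\ge1$. From this tree one can compute, in linear time, a partition of $\Ac$ into $a\ge0$ \emph{pieces} and a \emph{remainder} such that
\begin{enumerate}
\item each piece has at least $m$ and fewer than $2m$ members, and the remainder has fewer than $m$;
\item each piece and the remainder have $\lambda\le(a+1)\ell$; and
\item at least $a/2$ pieces have $\lambda\le2\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Process the nodes from the bottom up. When a node has at least $m$ unassigned leaves below it, mark it and make these leaves a piece. This gives the first property. A piece is a marked node minus its nearest marked descendants, and the remainder is the root minus the topmost marked nodes. This gives the second. In the forest formed by the marked nodes, at least half of the nodes have at most one child, which gives the third.
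\end{proof}

\subsection{Parameterized graph problems}\label{sec:problems}

We follow~\cite[Section~3.3]{BHJK25}. A \emph{parameterized graph problem} $\Pi$ is an isomorphism-invariant set of pairs $(G,j)$, with $j\in\mathbb Z$, that contains either all or none of the pairs with $j<0$. Its optimum $\opt_\Pi(G)$ is the least or the greatest $j$ with $(G,j)\in\Pi$, for minimization or maximization respectively. It is \emph{linearly treewidth-bounding} on $\Gc$ if $\twmod(G)=\OO(\opt_\Pi(G))$ on $\Gc$ for some fixed $\eta$. A class is \emph{$\cmso$-definable} if it consists of the models of a sentence of counting monadic second-order logic.

Let $Y$ and $Y'$ be graphs that both contain a vertex set $S$. They are \emph{equivalent over $S$ with shift $\delta$} if, for every $j$ and every graph $Q$ that meets $Y\cup Y'$ only in vertices of $S$,
\[
(Q\cup Y,j)\in\Pi\iff(Q\cup Y',j-\delta)\in\Pi .
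\]
The problem has \emph{FII} if, for every finite $S$, there are finitely many classes of graphs under equivalence over $S$ with some shift. We call $(Y',\delta)$ a \emph{replacement} for $(Y,S)$ if in addition $\delta\ge0$ and $Q\cup Y\in\Gc\iff Q\cup Y'\in\Gc$ for all such $Q$. The vertices of $Y'$ outside $S$ are always given fresh names. The existence of progressive representatives has the following consequence.

\begin{lemma}[{\cite{BFL16}; see \cite[Section~8.1]{BHJK25}}]\label{lem:rep}
Let $\Pi$ have FII and let $\Gc$ be $\cmso$-definable. For every $\ell$ there is $\gamma$ such that every $(Y,S)$ with $|S|\le\ell$ has a replacement with at most $\gamma$ vertices.
\end{lemma}

\section{Existence of mergeable families}\label{sec:existence}

In this section and the next, clusters are strong. Fix $c\ge1$, and put
\[
k=18c-1,\qquad w=3(k+1).
\]
A \emph{clustering} of $G$ is a partition $\Zc$ of the items of $\Hc(G)$ into clusters of treewidth at most $k$, where each $Z\in\Zc$ comes with a parse tree $P(Z)$ of width at most $9\,\tw(Z)+8$. By Lemma~\ref{lem:wltw}, each of these clusters has $\lambda\le w$.

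A cluster is \emph{proper} if its interior is nonempty. In a non-proper cluster $Z$, each item is a component, so by uniformity each item has vertex set $\bd(Z)$. Thus a non-proper cluster is a single item, and distinct non-proper clusters have distinct boundaries. Put
\[
R=\bigcup_{Z\in\Zc}\bd(Z),\qquad \mu(\Zc)=2|R|+|\{Z\in\Zc: Z\text{ is proper}\}|.
\]

For $\Sc\subseteq\Zc$, let $L(\Sc)$ be the graph on $\bigcup_{Z\in\Sc}\bd(Z)$ obtained by making $\bd(\Sc)$ and each $\bd(Z)$, $Z\in\Sc$, a clique. We call $\Sc$ \emph{light} if $\tw(L(\Sc))\le k$ and $P(Z)$ has width at most $k$ for all $Z\in\Sc$. We call $\Sc$ \emph{mergeable} if it is light, $|\Sc|\ge3$, and $\bigcup\Sc$ is a cluster. The goal of this section is the following lemma.

\begin{lemma}\label{lem:exist}
There are integers $s$ and $C$, computable from $c$, such that every clustering $\Zc$ of a graph $G$ with $\mu(\Zc)>C\cdot\prot^*_c(G)$ has a mergeable subfamily with at most $s$ members.
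\end{lemma}

\subsection{Basic properties of clusterings}

\begin{lemma}\label{lem:basic}
Let $\Zc$ be a clustering and let $\Sc\subseteq\Zc$.
\begin{enumerate}
\item[(a)] Attaching the trees $P(Z)$ of the proper clusters to a root with bag $R$ gives a $(\mu(\Zc),162c)$-protrusion decomposition of $G$.
\item[(b)] If $\Sc$ is light, then $\tw(\Sc)\le k$ and $\lambda(\Sc)\le k+1$.
\item[(c)] If $\bigcup\Sc$ is a cluster and $\tw(\Sc)\le2c-1$, then $\Sc$ is light.
\item[(d)] If $\Sc$ is mergeable, then replacing its members by their union decreases $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The items of non-proper clusters are covered by $R$. A vertex of $\inter(Z)$ occurs only in $P(Z)$, and $R\cap V(Z)=\bd(Z)$ lies in the top bag of $P(Z)$. The non-root bags have size at most $9k+9=162c$.

(b) Take a tree decomposition of $L(\Sc)$ of width at most $k$. Each of the cliques $\bd(\Sc)$ and $\bd(Z)$ lies in a bag. Attach each $P(Z)$ to a bag containing $\bd(Z)$.

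(c) Each $P(Z)$, $Z\in\Sc$, has width at most $9(2c-1)+8=k$. By Lemmas~\ref{lem:wltw} and~\ref{lem:refine}, the family $\Sc$ has a parse tree of width at most $k$. By Lemma~\ref{lem:parse}, it is a tree decomposition of $L(\Sc)$.

(d) The set $R$ does not grow, and the number of proper clusters grows by at most one. If a block of $\Sc$ has two or more members, then a vertex leaves $R$, so $\mu$ decreases. Otherwise all members have boundary $\bd(\Sc)$, by Lemma~\ref{lem:lift}. Then at most one of them is non-proper, so at least two proper clusters are replaced by one.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:exist}}

Put $m=3\kappa(24c)$ and $s=2m$. We assume that no mergeable subfamily has at most $s$ members, and bound $\mu(\Zc)$.

Let $q=\prot^*_c(G)$. Choose $D\subseteq E(G)$ and a $(p,c)$-protrusion decomposition of $G_0=G-D$ with $|D|+p=q$. Let $X$ be its root bag. For the $i$th protrusion, let $W_i$ be the union of its bags, and put $X_i=W_i\cap X$ and $U_i=W_i\setminus X$. Then $|X_i|\le c$, the sets $U_i$ partition $V(G)\setminus X$, every $G_0$-neighbor of a vertex of $U_i$ lies in $W_i$, and $\tw(G_0-X)\le c-1$.

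Call $Z\in\Zc$ \emph{bad} if it contains an edge of $D$ or $\inter(Z)$ meets $X$, and \emph{good} otherwise. Clusters are disjoint and have disjoint interiors, so at most $q$ of them are bad.

\begin{claim}\label{cl:assign}
If $Z$ is good and $V(Z)\not\subseteq X$, then $\bd(Z)\subseteq W_i$ for some $i$.
\end{claim}
\begin{proof}
If $Z$ is not proper, it is a vertex or an edge of $G_0$ that meets some $U_i$, so $V(Z)\subseteq W_i$. Otherwise, take a component $Y$ of $Z$ that meets $\inter(Z)$. The set $V(Y)\cap\inter(Z)$ is connected in $G_0-X$, so it lies in one $U_i$. Every item of $Y$ meets this set, so $V(Y)\subseteq W_i$. By uniformity, $\bd(Z)=\bd(Y)\subseteq W_i$.
\end{proof}

\emph{Assign} each cluster as in Claim~\ref{cl:assign} to one such $i$. Let $\Zc_i$ be the family assigned to $i$, and put $A_i=\bigcup\Zc_i$ and $b_i=\lambda(A_i)$.

\begin{claim}\label{cl:union}
We have $\tw(A_i)\le2c-1$ for all $i$, and $\sum_ib_i\le(c+w)q$.
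\end{claim}
\begin{proof}
For $Z\in\Zc_i$, every vertex of $V(Z)\cap X$ lies in $\bd(Z)\subseteq W_i$, hence in $X_i$. So $G[A_i]-X_i$ is a subgraph of $G_0-X$, which proves the first bound.

Let $v\in\bd(A_i)\setminus X_i$. Then $v\notin X$, and $v\in\bd(Z)\cap\bd(Z')$ for some $Z\in\Zc_i$ and $Z'\in\Zc\setminus\Zc_i$. In particular, $v\in U_i$. If $Z'$ were good, it would be assigned to some $i'\ne i$, giving $v\in U_{i'}$, which is impossible. So $v$ lies in the boundary of a bad cluster. There are at most $wq$ such vertices, and each lies in only one $U_i$. Finally, $\sum_i|X_i|\le cq$.
\end{proof}

\begin{claim}\label{cl:count}
We have $|\Zc_i|<s(2b_i+1)$.
\end{claim}
\begin{proof}
Assume $\Zc_i\ne\emptyset$. Form a hypergraph from the items of $A_i$ and one new item, a \emph{marker}, with vertex set $\{v\}$ for each $v\in\bd(A_i)$. Every subset of $A_i$ has the same boundary there as in $\Hc(G)$. So the members of $\Zc_i$ and the individual markers form a family in this hypergraph. That family has empty boundary and treewidth at most $2c-1$. By Lemma~\ref{lem:refine}, it has a parse tree in which every node has $\lambda\le12c$.

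Apply Lemma~\ref{lem:cut} with parameter $m$, obtaining $a$ pieces. Suppose that $a>2b_i$. Then some piece with $\lambda\le24c$ contains no marker, so it is a subfamily of $\Zc_i$. It has at least $3\kappa(24c)$ and fewer than $s$ members. By Lemma~\ref{lem:partition}, it has a subfamily with at least three members whose union is a cluster. This subfamily is light by Lemma~\ref{lem:basic}(c), and hence mergeable, contrary to our assumption. Thus $a\le2b_i$, and $|\Zc_i|<2m(a+1)\le s(2b_i+1)$.
\end{proof}

There are at most $q$ protrusions, so at most $s(2c+2w+1)q$ clusters are assigned. Every proper cluster is bad or assigned. Every vertex of $R$ lies in $X$ or in the boundary of a bad or assigned cluster. Therefore $\mu(\Zc)\le Cq$ for
\[
C=2+(2w+1)\bigl(1+s(2c+2w+1)\bigr).\tag*{\qed}
\]

\section{Dynamic local search}\label{sec:search}

We next show how to find a mergeable family. A \emph{step} changes a clustering, and possibly the graph, by removing $\OO_c(1)$ clusters and adding $\OO_c(1)$ clusters. We require that the surviving clusters keep their parse trees and that every family of them keeps its boundary. A new cluster is given by its boundary and the width of its parse tree.

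\begin{lemma}\label{lem:search}
There is a data structure that follows an initially empty clustering in $\OO_c(\log|G|)$ worst-case time per step. In $\OO_c(1)$ time, it either returns a mergeable family with at most $(k+1)s$ members, or correctly reports that no mergeable family has at most $s$ members.
\end{lemma}
\begin{proof}
For each $v\in R$, we store the list of clusters whose boundary contains $v$, together with its length. These lengths determine $\bd(\Sc)$ from the boundaries of the members of $\Sc$. So for $|\Sc|=\OO_c(1)$, we can construct $\torso(\Sc)$ and decide by brute force, in $\OO_c(1)$ time, whether $\Sc$ is light or mergeable.

Adapting a term from~\cite{BHJK25}, call a light family with at most $s$ members and exactly one block a \emph{chip}. A chip with boundary $S$ is a class of the equivalence relation on $\Zc$ generated by sharing a boundary vertex outside $S$. Hence distinct chips with the same boundary are disjoint.

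Let $\Lambda_S$ be a list of the chips with boundary $S$, and put $h=k+1$. A \emph{candidate} for $S$ is a union of some of the first $h$ chips of $\Lambda_S$. Call $S$ \emph{active} if one of its candidates is mergeable.

\begin{claim}
If a mergeable family $\Sc$ has at most $s$ members, then $S=\bd(\Sc)$ is active.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:lift}, each block $\Cc$ of $\Sc$ has boundary $S$. So $L(\Cc)$ is a subgraph of $L(\Sc)$, and $\Cc$ is a chip in $\Lambda_S$. If $|\Lambda_S|\le h$, then $\Sc$ itself is a candidate.

Otherwise, let $\Sc'$ be the union of the first $h\ge3$ chips. A further chip has boundary $S$ and is disjoint from $\Sc'$, so $\bd(\Sc')=S$. The blocks of $\Sc'$ are therefore these $h$ chips, and $\Sc'$ is uniform. The graph $L(\Sc')$ is obtained by gluing their graphs along the clique $S$, so $\Sc'$ is light.

Finally, consider a partition of $\Sc'$ into two sides. If one side contains a whole chip, then its boundary contains $S$. If not, every chip is split, and each contributes a different vertex outside $S$ to the boundary of both sides. Since $h\ge|S|$ by Lemma~\ref{lem:basic}(b), the family $\Sc'$ is well-linked. By Lemma~\ref{lem:lift}, it is mergeable.
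\end{proof}

We store the nonempty lists $\Lambda_S$ in a balanced search tree keyed by $S$. We also store a list of the active sets, each with a mergeable candidate. A query returns the first such candidate, if there is one.

It remains to handle a step. A family of surviving clusters keeps its torso, so it is a chip or mergeable after the step exactly when it was before. Thus only chips containing a removed or added cluster are affected.

The members of a chip are connected through vertices that lie in at most $s$ clusters of $\Zc$. So the chips containing $Z$ consist of clusters reachable from $Z$ by at most $s$ moves through such vertices. There are $\OO_c(1)$ such clusters, and we can test all their subfamilies in $\OO_c(1)$ time. In particular, there are $\OO_c(|G|)$ chips in total.

Before the step, we delete the chips containing a removed cluster, using pointers from clusters to their chips. After the step, we insert the chips containing a new cluster. We then retest the candidates of the $\OO_c(1)$ lists that changed. This takes $\OO_c(1)$ search tree operations.
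\end{proof}

\section{Balancing protrusions}\label{sec:balance}

In this section, clusters may be of either kind and $k\ge1$ is arbitrary. Put
\[
w=3(k+1),\qquad F=11\,\kappa(22w),
\]
and let $B\ge5F$ be an even integer. Note that $2^{\OO(k)}\le B^{\OO(1)}$.

\begin{lemma}\label{lem:forest}
There is a deterministic data structure that maintains an initially empty graph $G$ and a partition $\Zc$ of the items of $\Hc(G)$ into clusters of treewidth at most $k$. For each $Z\in\Zc$, it stores a parse tree $P(Z)$ of width at most $9\,\tw(Z)+8$. It supports two operations.
\begin{itemize}
\item $\mathsf{Update}$ applies an update to $G$. It removes at most $3$ clusters from $\Zc$ and adds at most $3F+3$.
\item $\mathsf{Merge}(\Ac)$ takes a family $\Ac\subseteq\Zc$ with $|\Ac|\le B$ whose union is a cluster of treewidth at most $k$. It replaces $\Ac$ by that union, whose parse tree has depth $\OO(B\log|G|)$.
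\end{itemize}
Both report the removed and added clusters. The other clusters keep their parse trees, and every family of them keeps its boundary. Both operations take $B^{\OO(1)}\log|G|$ worst-case time. The run of an automaton on the trees $P(Z)$ is maintained at the cost of a factor $\tau$.
\end{lemma}

\subsection{Layered forests}

A \emph{layered forest} is a rooted forest whose leaves are the items of $\Hc(G)$, with the following properties.
\begin{enumerate}
\item The leaves are on level $0$. Every other node has between $1$ and $B$ children, all on the level just below its own.
\item For each node $t$, the set $Z_t$ of leaves below $t$ is a cluster of treewidth at most $k$. In particular, $\lambda(Z_t)\le w$.
\item Each node $t$ stores its parent, its children, its level, $\bd(Z_t)$, and a pointer to a parse tree $P_t$ of $Z_t$ of width at most $9\,\tw(Z_t)+8$.
\end{enumerate}
The partition $\Zc$ consists of the sets of the roots.

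To create a node $t$ with given children, we apply Lemma~\ref{lem:refine} with $j=\tw(Z_t)$ to the family of their sets. In the resulting tree, we substitute for each leaf the parse tree of the corresponding child, by a pointer. The result $P_t$ has the required width, because $\tw$ is monotone. It has depth at most $B$ times the level of $t$. We record its width and evaluate the automaton on its fewer than $B$ new nodes. All of this takes $B^{\OO(1)}\tau$ time.

The tree $P_t$ is \emph{never modified}, even if the children of $t$ are later replaced. It remains a parse tree of $Z_t$ with correct states as long as the subsets of $Z_t$ keep their boundaries. Likewise, when a set $Z$ enters $\Zc$, we let $P(Z)$ be the parse tree of its root, and keep that pointer until $Z$ leaves $\Zc$.

\begin{lemma}\label{lem:group}
Let $\Ac$ be a family with $|\Ac|\le5B$, $\tw(\Ac)\le k$, and $\lambda(\Ac)\le2w$. In time $B^{\OO(1)}$, one can partition $\Ac$ into at most $F$ subfamilies, each with at most $B$ members, whose unions are clusters.
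\end{lemma}
\begin{proof}
Lemma~\ref{lem:refine} gives a parse tree of $\Ac$ whose nodes have $\lambda\le2w$. Apply Lemma~\ref{lem:cut} with $m=B/2$. There are at most $10$ pieces and a remainder, each with fewer than $B$ members and $\lambda\le22w$. Apply Lemma~\ref{lem:partition} to each of them.
\end{proof}

\subsection{Rebalancing}

Let $N=|G|$, and let $n_i$ be the number of \emph{non-root} nodes on level $i$. Level $i$ is \emph{overfull} if $n_i>N/2^i$. Level $0$ is never overfull. The \emph{excess} of the forest is
\[
\Phi=\sum_{i\ge0}\max\bigl(0,\;n_i-\lfloor N/2^i\rfloor\bigr).
\]
Between operations, we keep $\Phi=0$. Then every node is on a level at most $\log_2N+1$, since a node on level $i+1$ implies $n_i\ge1$.

Let $d(t)$ and $g(t)$ be the numbers of children and grandchildren of $t$. A node $t$ on level $2$ or higher is \emph{loose} if
\begin{enumerate}
\item[(i)] $t$ is a root and $d(t)=1$, or
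\item[(ii)] $d(t)\ge2$ and $g(t)<5\,d(t)$.
\end{enumerate}

\begin{lemma}\label{lem:repair}
Given a loose node on level $i+1$, one can in time $B^{\OO(1)}\tau$ modify the layered forest so that $n_i$ decreases, while all other counts $n_{i'}$ and the partition $\Zc$ are unchanged.
\end{lemma}
\begin{proof}
Let $t$ be the node. In case (i), we delete $t$, and its child becomes a root.

In case (ii), we replace the children of $t$ by fewer new nodes with the same grandchildren. If $g(t)\le B$, one new node suffices, since $Z_t$ is a cluster. Otherwise $B<g(t)<5\,d(t)\le5B$. Lemma~\ref{lem:group} then distributes the grandchildren among at most $F\le B/5<d(t)$ new nodes. The set $Z_t$ is unchanged, so the parse trees stored at $t$ and at its ancestors remain valid.
\end{proof}

The next lemma is the core of the scheme.

\begin{lemma}\label{lem:max}
If $\Phi>0$, then there is an overfull level $i$ such that level $i+1$ contains a loose node.
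\end{lemma}
\begin{proof}
Choose $i$ to maximize $2^in_i$. This level is overfull, so $i\ge1$ and $n_i>0$. By maximality, $n_{i+1}\le n_i/2$ and $n_{i-1}\le2n_i$.

Suppose that no node on level $i+1$ is loose. Then each node $t$ on that level either is a non-root with $d(t)=1$ or satisfies $d(t)\le g(t)/5$. The values $d(t)$ sum to $n_i$, and the values $g(t)$ sum to at most $n_{i-1}$. Hence
\[
n_i\le n_{i+1}+\frac{n_{i-1}}5\le\Bigl(\frac12+\frac25\Bigr)n_i,
\]
a contradiction.
\end{proof}

We store each count $n_i$ and, for each level, a doubly linked list of its loose nodes. Whether $t$ is loose depends only on whether it is a root and on the degrees of $t$ and its children. So the lists can be kept up to date in $B^{\OO(1)}$ time per created, deleted, or reattached node.

\begin{lemma}\label{lem:rebalance}
A layered forest of height $\OO(\log N)$ and excess $\Phi$ can be turned into one of excess $0$ with the same partition $\Zc$, in time $B^{\OO(1)}\tau\cdot(\Phi+\log N)$.
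\end{lemma}
\begin{proof}
Call level $i$ \emph{urgent} if it is overfull and level $i+1$ contains a loose node. We scan the levels once to list the urgent ones. While some level $i$ is urgent, we apply Lemma~\ref{lem:repair} to a loose node on level $i+1$. A repair affects only $n_i$ and the loose nodes on levels $i$, $i+1$, and $i+2$, so the list of urgent levels is updated within the same time bound. Each repair decreases $\Phi$. When no level is urgent, $\Phi=0$ by Lemma~\ref{lem:max}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:forest}}

Each operation first changes the forest so that $\Phi=\OO(B\log N)$, and then calls Lemma~\ref{lem:rebalance}. We store the items in a balanced search tree and keep the degree of each vertex.

\paragraph{Merging.}
Let $h$ be the highest level of a root representing a member of $\Ac$. We raise each of these roots to level $h$ by a chain of unary nodes, and create a common parent on level $h+1$. Each $n_i$ with $i\le h$ grows by at most $B$, and the others do not change. Since $h\le\log_2N+1$, the bounds on the excess, the time, and the depth of the new parse tree follow.

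\paragraph{Exposing an item.}
The following subroutine turns a leaf $e$ into a root. Let $e=t_0,t_1,\dots,t_h$ be its path to the root. For $i=0,\dots,h$, we construct a set $\Pc_i$ of at most $F$ new nodes on level $i$ whose leaf sets partition $Z_{t_i}\setminus\{e\}$. Start with $\Pc_0=\emptyset$.

For $i\ge1$, let $\Ac_i$ be the family given by $\Pc_{i-1}$ and the children of $t_i$ other than $t_{i-1}$. It has at most $B+F\le5B$ members. Its union is $Z_{t_i}\setminus\{e\}$, so $\tw(\Ac_i)\le k$ and $\lambda(\Ac_i)\le w+2\le2w$. Its boundary can be read from the torso of $\Ac_i\cup\{\{e\}\}$, since we know $\bd(Z_{t_i})$. We apply Lemma~\ref{lem:group} and create one node of $\Pc_i$ for each subfamily. If $\Ac_i$ is empty, so is $\Pc_i$.

Finally, we delete $t_1,\dots,t_h$. One cluster of $\Zc$ has been replaced by $\{e\}$ and at most $F$ others. The height has not grown, and each $n_i$ has grown by at most $F$. The time is $B^{\OO(1)}\tau\log N$.

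\paragraph{Updating the graph.}
To insert an isolated vertex $v$, we add $e_v$ as a root. To delete one, we expose $e_v$ and remove it. No other boundary changes.

To insert an edge $uv$, we expose $e_u$ and $e_v$ and add $e_{uv}$ as a root. To delete it, we expose all three items and remove $e_{uv}$. Consider any item set $Y$ that avoids these three items. If $u\in V(Y)$, then $u\in\bd(Y)$ both before and after the update, because $e_u\notin Y$. The same holds for $v$. So $\bd(Y)$ does not change. Hence all other nodes remain clusters, and their parse trees and states remain valid. We recreate the leaves $e_u$ and $e_v$ with their new boundaries, and report them as new clusters.

At most three old clusters are removed, and at most $3F+3$ are added. The value of $N$ changes by one, so each threshold $\lfloor N/2^i\rfloor$ changes by at most one. The excess is therefore $\OO(F\log N)$, and Lemma~\ref{lem:rebalance} finishes the operation. \qed

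\section{Assembling the main data structure}\label{sec:assemble}

We first derive the dynamic treewidth theorem, which needs no local search.

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Use Lemma~\ref{lem:forest} with weak clusters and $B=5F=2^{\OO(k)}$. Between updates, $\Zc$ consists of the set of all items, or is empty if $G$ is. After $\mathsf{Update}$, there are at most $3F+4\le B$ clusters. Their union has empty boundary and treewidth at most $k$, so we can merge them if $G$ is nonempty. By Lemma~\ref{lem:parse}, the resulting parse tree is the required decomposition.
\end{proof}

Theorem~\ref{thm:main} follows from~\eqref{eq:protstar} and the following stronger statement.

\begin{theorem}\label{thm:technical}
For every $c\ge1$ and every dynamic graph $G$, one can deterministically maintain a clustering $\Zc$ with $\mu(\Zc)\le C\cdot\prot^*_c(G)$, the set $R$, and the run of an automaton on the trees $P(Z)$. Each update takes $\OO_c(\tau\log|G|)$ worst-case time, removes and adds $\OO_c(1)$ clusters, and leaves all other clusters and their parse trees untouched.
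\end{theorem}
\begin{proof}
We first check that an update decreases $\prot^*_c$ by at most one. Passing to a subgraph cannot increase $\prot_c$ or $\prot^*_c$, so insertions cause no decrease. If an edge $e$ is deleted, then $\prot^*_c(G)\le\prot^*_c(G-e)+1$, by adding $e$ to $D$. If an isolated vertex is deleted, the same inequality follows by adding it to the root bag.

Use Lemma~\ref{lem:forest} with strong clusters, $k=18c-1$, and an even $B\ge\max(5F,(k+1)s)$. Each of its operations is a step in the sense of Section~\ref{sec:search}, and we pass it to the data structure of Lemma~\ref{lem:search}, which also maintains $R$.

For the empty graph, $\mu=0$. Suppose that the bound on $\mu$ holds before an update. The operation $\mathsf{Update}$ adds at most $3F+3$ clusters, so it increases $\mu$ by at most $J=(3F+3)(2w+1)$. For the new graph $G$, we therefore have
\[
\mu(\Zc)\le C\cdot\prot^*_c(G)+C+J.
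\]
Up to $C+J$ times, we now request a mergeable family and merge it. This is permitted by Lemma~\ref{lem:basic}(b), and each merge decreases $\mu$ by Lemma~\ref{lem:basic}(d). If all $C+J$ merges take place, the bound is restored. If a request fails, the bound holds by Lemma~\ref{lem:exist}. In total we perform $\OO_c(1)$ operations, each in $\OO_c(\tau\log|G|)$ worst-case time.
\end{proof}

The protrusion decomposition is that of Lemma~\ref{lem:basic}(a). To initialize, we insert the vertices and then the edges of $G$ one at a time. This proves Theorem~\ref{thm:main}.

\section{Dynamic kernelization}\label{sec:kernel}

We use the protrusion replacement automaton of~\cite[Section~8]{BHJK25}, which has a short description on parse trees. In this section, hidden constants depend on $\Pi$, $\Gc$, and $c$.

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Let $\gamma\ge2$ be given by Lemma~\ref{lem:rep} for $\ell=162c$. Fix a finite table that gives a replacement with at most $\gamma$ vertices for every $(Y,S)$ with $|V(Y)|\le2\gamma$ and $|S|\le\ell$, up to renaming vertices.

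The state of a parse tree node $A$ is a replacement $(Y_A,\delta_A)$ for $(G[A],\bd(A))$ with at most $\gamma$ vertices. For a leaf, we read it from the table. Suppose that $A$ has children $A_1$ and $A_2$. Each $G[A_i]$ meets the other one, and any graph attached at $\bd(A)$, only in $\bd(A_i)$. Replacing them one after the other shows that $(Y_{A_1}\cup Y_{A_2},\delta_{A_1}+\delta_{A_2})$ is a replacement for $(G[A],\bd(A))$. We shrink it using the table and add the shifts. Each node contributes a bounded shift, so $\delta_A=\OO(|A|)$, and the evaluation time is $\OO(1)$.

Run Theorem~\ref{thm:technical} with this automaton. Let $K$ be the union of the graphs $Y_Z$ for proper $Z\in\Zc$ and the graphs $G[Z]$ for non-proper $Z\in\Zc$. Let $\Delta$ be the sum of $\delta_Z$ over the proper clusters. Replacing these clusters one at a time proves the first two properties. Moreover,
\begin{equation}\label{eq:size}
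|V(K)|=\OO(\mu(\Zc)),\qquad |E(K)\setminus E(G[R])|=\OO(\mu(\Zc)),\qquad \mu(\Zc)=\OO(\prot^*_c(G)),
\end{equation}
which proves the third.

An update changes $\OO(1)$ clusters, each contributing $\OO(1)$ vertices and edges to $K$. In a balanced search tree, we count for each vertex and edge of $K$ the clusters that contribute it. The $\OO(1)$ net changes to $K$ and the change to $\Delta$ are then found in $\OO(\log|G|)$ time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
By~\eqref{eq:size}, it suffices to bound $\prot^*_c(G)$ and $|E(G[R])|$.

In case (a), use~\eqref{eq:sparse} and the fact that topological-minor-free graphs have linearly many edges~\cite{Mad67}.

In case (b), the graph $G[R]$ has $\OO(|R|)$ edges. We use the following result of~\cite[Section~4]{GHO17}. If $G$ lies in a fixed class of bounded expansion and deleting $m$ vertices leaves treedepth at most $d$, then $G$ has an $(\OO(m+1),\OO(1))$-protrusion decomposition.

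In case (c), take $c=\eta+1$, and let $D$ be a set of $m$ edges with $\tw(G-D)\le\eta$. Then $\prot^*_c(G)\le m+1$ and $|E(G[R])|\le m+\eta|R|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domset}]
\textsc{Dominating Set} has FII and is linearly treewidth-bounding on planar graphs~\cite{BFL16,FLST20}, and planarity is $\cmso$-definable. Corollary~\ref{cor:kernel}(a) gives a planar graph $K$ of size $\OO(\opt(G))$ with $\opt(K)+\Delta=\opt(G)$; it is empty when $G$ is. As in~\cite{BHJK25}, we add $\Delta\le\opt(G)$ isolated vertices to $K$. One update changes a domination number by at most one, so $\Delta$ changes by $\OO(1)$ per update to $G$.
\end{proof}

\section{Conclusions}\label{sec:concl}

Approximately optimal protrusion decompositions, and the kernels they yield, can be maintained on all graphs in worst-case logarithmic time with constantly many changes at the root. We close with what our proofs do not give.

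\paragraph{Prefix-rebuilding updates.}
A repair changes a node of the layered forest without visiting its ancestors. This is why our output consists of immutable parse trees, without parent pointers, in which an update can swap in a large subtree built earlier. The layered forest itself is modified in place at $\OO_k(\log|G|)$ nodes per update, but these nodes need not form a prefix. We do not know whether prefix-rebuilding updates of worst-case size $\OO_k(\log|G|)$ are possible.

\paragraph{Constants and initialization.}
The approximation factor $C$ in Theorem~\ref{thm:main} is $2^{\OO(c^2)}$, and we have not tried to optimize it or the width $162c$. It would be interesting to make $C$ polynomial in $c$. Our initialization takes $\OO_c(|G|\log|G|)$ time, as in~\cite{BHJK25}, and we leave linear time open.

\paragraph{Further applications.}
Bertram et al.\ ask for a dynamic constant-factor approximation of \textsc{Feedback Vertex Set} on general graphs. Theorem~\ref{thm:main} makes protrusion replacement available there, but does not by itself answer the question.

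\begin{thebibliography}{BHJK25}
\small

\bibitem[AFN04]{AFN04}
J.~Alber, M.~R. Fellows, and R.~Niedermeier. Polynomial-time data reduction for dominating set. \emph{J. ACM} 51(3), 2004.

\bibitem[And99]{And99}
A.~Andersson. General balanced trees. \emph{J. Algorithms} 30(1), 1999.

\bibitem[BFL$^+$16]{BFL16}
H.~L. Bodlaender, F.~V. Fomin, D.~Lokshtanov, E.~Penninkx, S.~Saurabh, and D.~M. Thilikos. (Meta) kernelization. \emph{J. ACM} 63(5), 2016.

\bibitem[BHJK25]{BHJK25}
C.~Bertram, D.~Haun, M.~V. Jensen, and T.~Korhonen. Dynamic meta-kernelization. arXiv:2511.03461, 2025.

\bibitem[BNPZ26]{BNPZ26}
B.~Bosek, W.~Nadara, Mi.~Pilipczuk, and A.~Zych-Pawlewicz. Dynamic domination and independence in sparse graphs. arXiv:2607.22384, 2026.

\bibitem[Bod93]{Bod93}
H.~L. Bodlaender. Dynamic algorithms for graphs with treewidth 2. In \emph{WG}, 1993.

\bibitem[Bro14]{Bro14}
T.~Brown. B-slack trees: space efficient B-trees. In \emph{SWAT}, 2014. Full version arXiv:1712.05020.

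\bibitem[BS26]{BS26}
A.~Bukov and S.~Solomon. Dynamic dominating set in uniformly sparse graphs. arXiv:2607.24514, 2026.

\bibitem[CFK$^+$15]{CFK15}
M.~Cygan, F.~V. Fomin, {\L}.~Kowalik, D.~Lokshtanov, D.~Marx, Ma.~Pilipczuk, Mi.~Pilipczuk, and S.~Saurabh. \emph{Parameterized Algorithms}. Springer, 2015.

\bibitem[DPR$^+$26]{DPR26}
D.~Dadush, Mi.~Pilipczuk, A.~Reinald, M.~Soko{\l}owski, and M.~W{\l}odarczyk. Dynamic detours. In \emph{ESA}, 2026. arXiv:2605.03225.

\bibitem[FLST20]{FLST20}
F.~V. Fomin, D.~Lokshtanov, S.~Saurabh, and D.~M. Thilikos. Bidimensionality and kernels. \emph{SIAM J. Comput.} 49(6), 2020.

\bibitem[Fre85]{Fre85}
G.~N. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. \emph{SIAM J. Comput.} 14(4), 1985.

\bibitem[GHO$^+$17]{GHO17}
J.~Gajarsk\'y, P.~Hlin\v{e}n\'y, J.~Obdr\v{z}\'alek, S.~Ordyniak, F.~Reidl, P.~Rossmanith, F.~S\'anchez Villaamil, and S.~Sikdar. Kernelization using structural parameters on sparse graph classes. \emph{J. Comput. Syst. Sci.} 84, 2017. arXiv:1302.6863.

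\bibitem[KLP$^+$16]{KLP16}
E.~J. Kim, A.~Langer, C.~Paul, F.~Reidl, P.~Rossmanith, I.~Sau, and S.~Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. \emph{ACM Trans. Algorithms} 12(2), 2016.

\bibitem[KMN$^+$23]{KMN23}
T.~Korhonen, K.~Majewski, W.~Nadara, Mi.~Pilipczuk, and M.~Soko{\l}owski. Dynamic treewidth. In \emph{FOCS}, 2023. arXiv:2304.01744.

\bibitem[Kor24]{Kor24}
T.~Korhonen. Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more. arXiv:2411.02658, 2024.

\bibitem[Kor25]{Kor25}
T.~Korhonen. Dynamic treewidth in logarithmic time. In \emph{FOCS}, 2025. arXiv:2504.02790.

\bibitem[KST18]{KST18}
E.~J. Kim, M.~Serna, and D.~M. Thilikos. Data-compression for parametrized counting problems on sparse graphs. arXiv:1809.08160, 2018.

\bibitem[Mad67]{Mad67}
W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.} 174, 1967.

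\bibitem[PD06]{PD06}
M.~P\u{a}tra\c{s}cu and E.~D. Demaine. Logarithmic lower bounds in the cell-probe model. \emph{SIAM J. Comput.} 35(4), 2006.

\bibitem[RS91]{RS91}
N.~Robertson and P.~D. Seymour. Graph minors. X. Obstructions to tree-decomposition. \emph{J. Combin. Theory Ser. B} 52(2), 1991.

\bibitem[RS95]{RS95}
N.~Robertson and P.~D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63(1), 1995.

\bibitem[SW26]{SW26}
R.~Sharma and M.~W{\l}odarczyk. Protrusion decompositions revisited: uniform lossy kernels for reducing treewidth and linear kernels for hitting disconnected minors. arXiv:2601.08424, 2026.

\end{thebibliography}
\end{document}
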